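# Range LIS in O(n log n) time, and faster sparse semi-local string comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let two strings have total length $N$, with $r$ matching pairs of positions and LCS length $p$. We solve their semi-local LCS problem deterministically in $O(N+r\log(2+Np/r))$ time. This improves both the $O(n\sqrt r)$ and the $O(np)$ bounds of Krusche and Tiskin. For permutations it gives $O(n\log n)$, improving Tiskin's $O(n\log^2 n)$ bound from 2010. As a consequence, a sequence can be preprocessed for range LIS length queries in $O(n\log n)$ time, which is optimal for inputs accessed by comparisons. The proof shows that the seaweed permutations of permutation instances are strongly clustered, and that this allows them to be multiplied in linear time.

## 1. Introduction

For strings $x,y$ of lengths $m,n$, let $M=\{(u,v):x_u=y_v\}$ be the set of *matches*. A *chain* is a sequence of matches strictly increasing in both coordinates. Put $N=m+n$ and $r=|M|$, and let $p$ be the maximum length of a chain, that is, the LCS length.

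The *semi-local LCS problem* asks for the LCS length of each string against every substring of the other, and of every prefix of either string against every suffix of the other. All these values are encoded by one permutation of $[N]=\{1,\dots,N\}$, the *seaweed permutation* (the core critical points of [KT09]). The task is to compute this permutation.

As in [KT09], we assume that the match lists are available. They are obtained by sorting the characters.

### Previous results

- For $m=n$, Krusche and Tiskin [KT09] gave algorithms with running times $O(n\sqrt r)$ and $O(np)$.
- Tiskin [T15] showed that two seaweed permutations of size $N$, or equivalently two simple unit-Monge matrices, can be multiplied in $O(N\log N)$ time. This gives $O(n\log^2 n)$ time for semi-local comparison of permutations, for range LIS preprocessing, and for maximum clique in circle graphs. By a standard reduction (Lemma 3 below), it gives $O(N+r\log^2 r)$ for general strings.
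- Gawrychowski, Gorbachev and Kociumaka [GGK25] extended the multiplication bound to core-sparse Monge matrices and added reporting queries to range LIS. Korogi [K26] obtained $O(n\log^2 n)$ preprocessing for weighted range LIS.

To our knowledge, $O(n\log^2 n)$ has remained the best bound even for unweighted length queries; see the comparison table in [K26].

### New results

All algorithms are deterministic and run on a word RAM with logarithmic word size. Logarithms are binary.

**Theorem A (main theorem).** Given any nonempty match set $M\subseteq[m]\times[n]$, its seaweed permutation can be computed in time
$$O\!\left(N+r\log\Big(2+\frac{Np}{r}\Big)\right).$$
In particular, two permutations of length $n$ can be compared semi-locally in $O(n\log n)$ time.

Each diagonal of the grid is a chain, so $r\le Np$. The bound is therefore $O(N+\sqrt{rNp})$, which for $m=n$ is at most both bounds of [KT09]. It is also $O(N+r\log(p+1))$, which saves at least a logarithmic factor in the $r$ term of the bound from [T15]. On dense instances, tabulation methods that save logarithmic factors over $mn$ can still be faster.

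**Corollary B.**

1. A sequence of $n$ elements from an ordered set, with LIS length $\ell$, can be preprocessed in $O(n\log(\ell+1))$ time so that the LIS length of any interval is returned in $O(\log(\ell+1))$ time. The elements are accessed only by comparisons.
2. A maximum clique of a circle graph, given by its $n$ chords, can be found in $O(n\log n)$ time.

Computing a single LIS length already requires $\Omega(n\log n)$ comparisons in the worst case [F75]. So part 1 is optimal as a function of $n$ for such inputs. We claim no lower bound for integer inputs.

We also improve multiplication for arbitrary permutations.

**Theorem C.** The seaweed product of any two permutations of $[N]$ can be computed in $O(N\log N/\log\log N)$ time.

### Approach

We keep Tiskin's divide-and-conquer algorithm for permutations, but make each merge take linear time. Section 3 proves that the permutations in a merge occupy only $O(N/\log N)$ squares of a grid of polylogarithmic side. Section 4 gives a multiplication algorithm that spends constant time per element and logarithmic time per occupied square. Sections 5 and 6 combine these results and extend them to general strings.

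Several tools are borrowed. Exchanging the tails of optimal paths is the standard argument behind Monge inequalities; see [S98]. Our multiplication sweep is close to the "bridge" rule for retroactive priority queues [DIL07]. The packed counters follow Dietz [D89] and the range min-max trees of [NS14].

We use two data structures as black boxes.

- **Dynamic fusion nodes [PT14].** A set of integers whose size is polynomial in the word length can be maintained in linear space, with insertion, deletion and rank in deterministic constant time.
- **Range counting [C88].** A set of $s$ planar points can be preprocessed in $O(s\log s)$ time for orthogonal range counting in $O(\log s)$ time. This is needed only for queries.

## 2. Preliminaries

The facts in this section are standard. We prove them to fix conventions. Intervals such as $(a,c]$ consist of integers, and $\mathbf 1[\cdot]$ denotes an indicator.

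### The network

Draw an $m\times n$ grid, with rows numbered downwards and columns rightwards. Each cell receives one value from the left and one from the top.

- A match cell sends the left value down and the top value right.
- Any other cell sends the larger value down and the smaller value right.

The left end of row $u$ is input $m+1-u$, and the top of column $v$ is input $m+v$. The bottom of column $v$ is output $v$, and the right end of row $u$ is output $N+1-u$.

This is the transposition network of [KT09]. It has $N$ wires. A mismatch cell $(u,v)$ is a comparator on wires $c=m-u+v$ and $c+1$ that puts the larger value on wire $c$.

The *permutation of a network* is obtained by feeding label $i$ into input $i$, for every $i$, and mapping $i$ to the output it reaches. For the network of $M$, this is the seaweed permutation $\pi_M$.

Two properties follow directly from the cell rules.

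**(P1)** Applying a nondecreasing function to all values commutes with evaluating the network.

**(P2)** The transposed match set satisfies $\pi_{M^T}(N+1-i)=N+1-\pi_M(i)$.

Write $e(v)=\pi_M(m+v)$ for $v\in[n]$. Values move only down and right, so $e(v)\ge v$.

### Scores

For $0\le i\le n$ and $i\le j\le N$, let $H(i,j)$ be the maximum length of a chain in
$$R(i,j)=\{(u,v)\in M:\ i<v\le j,\ \ u\le N-j\}.$$
For $j\le n$ this compares $x$ with a substring of $y$. For $j\ge n$ it compares a prefix of $x$ with a suffix of $y$. The other semi-local scores arise by transposition.

**Lemma 1.** We have $H(i,j)=\#\{v\in(i,\min(j,n)]:e(v)>j\}$. Consequently, for $i\le i'\le\min(j,n)$,
$$H(i,j)-H(i',j)=\#\{v\in(i,i']:e(v)>j\}.\tag{1}$$

*Proof.* Using (P1), replace labels greater than $m+i$ by $1$ and all others by $0$. The first $i$ columns then carry only zeros. Let $D(u,v)$ be the maximum chain length in rows $[1,u]$ and columns $(i,v]$.

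We claim that a cell $(u,v)$ with $v>i$ sends $D(u,v)-D(u-1,v)$ right and $1-D(u,v)+D(u,v-1)$ down. Let its left and top inputs be $\lambda$ and $\tau$, and put $d=D(u-1,v-1)$. By induction, $D(u,v-1)=d+\lambda$ and $D(u-1,v)=d+1-\tau$. At a match, $D(u,v)=d+1$, so the claimed outputs are $\tau$ and $\lambda$. Otherwise $D(u,v)=d+\max(\lambda,1-\tau)$, so they are $\min(\lambda,\tau)$ and $\max(\lambda,\tau)$. This proves the claim.

For $j\le n$, summing along the bottom shows that $j-i-H(i,j)$ ones reach outputs at most $j$. All of them start in columns $(i,j]$, which gives the formula. For $j\ge n$, summing along the right ends of rows $1,\dots,N-j$ shows that $H(i,j)$ ones reach outputs greater than $j$. ∎

### Products

For a permutation $\alpha$ of $[N]$ and $0\le i,j\le N$, put
$$\alpha^\Sigma(i,j)=\#\{a>i:\alpha(a)\le j\}.$$

**Lemma 2** (Tiskin [T15]). If two transposition networks have permutations $\alpha$ and $\beta$, then their concatenation has the permutation $\gamma$ determined by
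$$\gamma^\Sigma(i,k)=\min_{0\le j\le N}\big(\alpha^\Sigma(i,j)+\beta^\Sigma(j,k)\big).\tag{2}$$

*Proof.* Fix $i$, and let $f(k)$ count the labels greater than $i$ on the first $k$ wires. A comparator on wires $c,c+1$ replaces $f(c)$ by $\min(f(c-1)+1,f(c+1))$ and changes nothing else. This operation commutes with pointwise minima and with adding constants.

Since $f$ has increments in $\{0,1\}$, we have $f(k)=\min_j(f(j)+\mathrm{id}^\Sigma(j,k))$. Take $f=\alpha^\Sigma(i,\cdot)$ and apply the second network to both sides. ∎

We write $\gamma=\alpha*\beta$ and call it the *seaweed product*. Every permutation is the permutation of some transposition network, obtained by reversing the swaps of bubble sort. So the product is defined for all pairs. Juxtaposition, as in $\beta^{-1}\gamma$, denotes ordinary composition.

### Reduction to permutations

Define $M^*\subseteq[r]\times[r]$ as follows. A match $(u,v)$ gets as its new row its rank in the lexicographic order by $(u,-v)$. Its new column is its rank in the order by $(v,-u)$. Then $M^*$ has exactly one match in every row and column, and its chains correspond exactly to those of $M$. Bucket sorting constructs it in $O(N+r)$ time.

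**Lemma 3.** From $\pi_{M^*}$ one can compute $\pi_M$ in $O(N+r)$ time.

*Proof.* For $j\le n$, let $\varphi(j)$ be the number of matches in the first $j$ columns. For $j>n$, let it be $r$ plus the number of matches in the last $j-n$ rows. With stars denoting quantities for $M^*$, we have $H(i,j)=H^*(\varphi(i),\varphi(j))$.

For $j>v$, equation (1) gives
$$\mathbf 1[e(v)=j]=H(v-1,j-1)-H(v,j-1)-H(v-1,j)+H(v,j).$$
By (1) for $M^*$, the right side counts the $v^*\in(\varphi(v-1),\varphi(v)]$ with $e^*(v^*)\in(\varphi(j-1),\varphi(j)]$. One scan of $e^*$ therefore finds all values $e(v)>v$. The remaining columns have $e(v)=v$. The left inputs are handled by (P2). ∎

## 3. Seaweed permutations are clustered

Throughout this section, $M$ has at most one match in each row and each column.

### A packing inequality

Seaweeds that do not cross have disjoint optimal chains associated with them. A window of columns contains few matches, so it cannot support many such seaweeds.

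**Lemma 4.** Suppose that
$$0\le a<v_1<\dots<v_q\le c\le n\qquad\text{and}\qquad c<e(v_1)<\dots<e(v_q).$$
Then
$$\sum_{t=1}^q\#\{v\in[v_t,c]:e(v)\ge e(v_t)\}\le c-a.$$

*Proof.* Put $i_t=v_t-1$ and $j_t=e(v_t)-1$, so that $i_t<c\le j_t$. Choose a longest chain $Z_t$ in $R(i_t,j_t)$.

We first show that these chains are pairwise disjoint. Suppose $Z_s$ and $Z_t$ share a match, where $s<t$. Exchanging their tails at that match gives chains in $R(i_s,j_t)$ and $R(i_t,j_s)$. Hence
$$H(i_s,j_s)+H(i_t,j_t)-H(i_s,j_t)-H(i_t,j_s)\le0.$$
By (1), the left side equals $\#\{v\in(i_s,i_t]:j_s<e(v)\le j_t\}$. This set contains $v_s$, a contradiction.

The part of $Z_t$ beyond column $c$ is a chain in $R(c,j_t)$. So the number of matches of $Z_t$ in columns $(a,c]$ is at least
$$H(i_t,j_t)-H(c,j_t)=\#\{v\in[v_t,c]:e(v)\ge e(v_t)\}.$$
These columns contain at most $c-a$ matches. Summing over the disjoint chains proves the lemma. ∎

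### Counting occupied squares

Let $g$ be a power of two. A *block* is an interval $(bg,(b+1)g]$ with $b$ an integer, and a *square* is a product of two blocks. Let $\operatorname{sq}_g(P)$ be the number of squares that meet a point set $P$. We identify a permutation with its graph. Translating a set by an integer vector, or applying $(i,j)\mapsto(N+1-i,N+1-j)$, increases $\operatorname{sq}_g$ by a factor of at most four.

A *dyadic interval* is an interval $(bh,(b+1)h]$ with $h$ a power of two and $b\ge0$ an integer.

**Lemma 5.** Let $k\le g\le h$ be powers of two. Let $X$ and $Y$ be the left and right halves of a dyadic interval of length $2h$, and let
$$P=\{(v,e(v)):v\in[n]\}\cap(X\times Y).$$
One can delete at most $(h/k)(1+\log h)$ points of $P$ so that the rest meets at most $4k(h/g)(1+\log h)$ squares.

*Proof.* We recursively process boxes $I\times J$, starting with $X\times Y$. The interval $I$ is always dyadic, and $J$ is an interval that may be empty. We stop when $|I|=g$.

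If $|I|>g$, split $I$ into its left and right halves $I_1,I_2$, and put $d=|I|/k$. Split $J$ into a lower part $J_1$ and an upper part $J_2$ so that $I_2\times J_2$ contains exactly $d$ points of $P$. If $I_2\times J$ has fewer than $d$ points, take $J_1=\emptyset$ and $J_2=J$ instead. Then:

- delete the points in $I_2\times J_2$;
- keep the points in $I_1\times J_1$;
- recurse on $I_1\times J_2$ and $I_2\times J_1$.

Consider an increasing sequence of $q\ge1$ points of $P$ in $I_1\times J_1$. Each has all $d$ deleted points above it and to its right. Write $I=(a,c']$ and apply Lemma 4 with $c=\min(c',n)$. Its hypothesis holds because $Y$ lies to the right of $X$. We obtain $qd\le|I|$, so $q\le k$.

Classify the points in $I_1\times J_1$ by the length of the longest increasing sequence in that box ending at them. This partitions them into at most $k$ decreasing sequences.

A monotone sequence in $I\times J$ meets at most $|I|/g+|J|/g+2$ squares. When $|I|=g$, the same bound holds for the whole box.

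At any one depth, the intervals $I$ partition $X$, the intervals $J$ partition $Y$, and there are at most $h/g$ boxes. So that depth deletes at most $h/k$ points, and its kept points meet at most $4kh/g$ squares. There are at most $1+\log h$ depths. ∎

**Theorem 6 (clustering).** Let $M$ have at most one match in each row and column, and let $k\le g\le N$ be powers of two. One can delete $O(N\log^2N/k)$ points of $\pi_M$ so that the rest meets $O(kN\log^2N/g)$ squares.

*Proof.* Let $N'<2N$ be the least power of two with $N'\ge N$, and consider the points $(v,e(v))$. Those with both coordinates in the same block meet at most $N'/g$ squares.

For any other point, take the smallest dyadic interval containing $v$ and $e(v)$. It has length $2h\ge2g$. Its left half contains $v$, and its right half contains $e(v)$. Apply Lemma 5 to every dyadic subinterval of $[N']$ of length at least $2g$. These intervals have total length $O(N\log N)$, which gives the stated bounds for the points $(v,e(v))$.

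Translating by $(m,0)$ gives the points of $\pi_M$ for the top inputs. The left inputs follow by applying the same argument to $M^T$ and using (P2). ∎

## 4. Adaptive multiplication

**Theorem 7.** Let $g=(\log N)^{O(1)}$ be a power of two. Given any permutations $\alpha,\beta$ of $[N]$, their product $\gamma=\alpha*\beta$ can be computed in time
$$O\Big(N+\big(\operatorname{sq}_g(\alpha)+\operatorname{sq}_g(\beta^{-1}\gamma)\big)\log N\Big).$$

We prove Theorem C along the way. We may assume that $N$ exceeds a suitable constant.

### 4.1 A greedy sweep

Maintain sets $S,T\subseteq[N]$, both initially empty. For each position $j$, define an increment, a height and a key:
$$\delta_j=\mathbf 1[j\in T]-\mathbf 1[j\in S],\qquad \eta(j)=\sum_{j'<j}\delta_{j'},\qquad \kappa_j=\beta(j)+N\cdot\mathbf 1[j\in S].$$
The keys are distinct, and $\eta(1)=0$. For $i=N,N-1,\dots,1$, do the following.

1. Put $t=\alpha(i)$, and find the largest $z\le t$ with $\eta(z)=0$.
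2. Find the position $s\in[z,N]$ with the smallest key, and output $\gamma(i)=\beta(s)$.
3. Insert $t$ into $T$, and then insert $s$ into $S$.

**Lemma 8.** The sweep computes $\gamma=\alpha*\beta$, and $\eta\ge0$ holds at all times.

*Proof.* Let $\gamma$ be the true product, and put
$$T_i=\{\alpha(a):a>i\},\qquad S_i=\{\beta^{-1}\gamma(a):a>i\}.$$
We show by induction that $(S,T)=(S_i,T_i)$ just before iteration $i$.

Join $s\in[N]$ to $t\in T_i$ whenever $t\le s$. The subsets of $[N]$ that can be matched into $T_i$ are the independent sets of a transversal matroid $\mathcal M_i$. By Hall's theorem, $U$ is independent exactly when
$$|U\cap[1,j]|\le|T_i\cap[1,j]|\quad\text{for all }j.\tag{3}$$
By König's theorem, the rank of any $U$ is $\min_j\big(|T_i\cap[1,j]|+|U\cap(j,N]|\big)$.

Let $U_k=\{s:\beta(s)\le k\}$. By (2), the rank of $U_k$ is $\gamma^\Sigma(i,k)=|S_i\cap U_k|$. This holds for every $k$, so $S_i$ is the basis chosen by the greedy algorithm with weights $\beta$. Thus $S_i$ is the minimum-weight basis of $\mathcal M_i$. In particular, (3) gives $\eta\ge0$ before iteration $i$.

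The minimum-weight basis $S_{i-1}$ of $\mathcal M_{i-1}$ is $S_i$ together with $\beta^{-1}\gamma(i)$. This additional element must therefore be the lightest $s\notin S_i$ for which $S_i\cup\{s\}$ is independent in $\mathcal M_{i-1}$. By (3), that independence condition is
$$\eta(j)+\mathbf 1[t<j]-\mathbf 1[s<j]\ge0\qquad(1\le j\le N+1).$$
It fails exactly when $\eta$ has a zero in $(s,t]$. So it holds exactly when $s\ge z$. Keys of elements in $S$ exceed all other keys, so step 2 selects the correct element.

Finally, inserting $t$ before $s$ keeps $\eta$ nonnegative between the two insertions. ∎

### 4.2 Constant time per tree level

The *summary* of a nonempty interval $I$ with first position $f$ consists of
$$\mathrm{sum}(I)=\sum_{j\in I}\delta_j,\qquad \mathrm{low}(I)=\min_{j\in I}\eta(j)-\eta(f),\qquad \mathrm{key}(I)=\min_{j\in I}\kappa_j.$$
It depends only on the increments and keys inside $I$. Summaries of adjacent intervals combine in constant time. An insertion into $S$ or $T$ changes $\mathrm{sum}(I)$ and $\mathrm{low}(I)$ by at most one each.

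Put $B=\lceil\sqrt{\log N}\rceil$. A *wide node* represents an interval divided into consecutive children $I_1,\dots,I_d$, with $d\le2B$. Define
$$o_c=\sum_{c'<c}\mathrm{sum}(I_{c'})\quad(c\le d+1),\qquad \mu_c=o_c+\mathrm{low}(I_c)\quad(c\le d).$$
Call child $c$ *minimal* if $\mu_c=\min_{c'}\mu_{c'}$.

**Lemma 9.** After $O(N)$ preprocessing shared by all nodes, a wide node can be built from its children's summaries in $O(B)$ time. It supports the following operations in constant amortized time.

- (a) Update one child's summary, changing its sum and low by at most one each and its key arbitrarily.
- (b) Given $c\le d+1$, return the last minimal child before $c$, if there is one.
- (c) Given $c\ge0$, return the smallest key among the children after $c$.
- (d) Return any $o_c$, or the summary of the node.

*Proof.* Keep the children's current summaries in an array and their keys in a dynamic fusion node. Rebuild the wide node after every $B$ updates. At a rebuild, record the exact values $o_c^0$ and $\mu_c^0$.

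Also keep a bit string that stores, for each child:

- the truncated difference $\min(\mu_c^0-\min_{c'}\mu_{c'}^0,\ 2B+1)$;
- the changes in its sum and low since the rebuild, both of which lie in $[-B,B]$;
- the rank of its current key among the children's keys.

The string has $O(B\log B)=o(\log N)$ bits. The functions of this string used below take $O(\log B)$ further argument bits, so they can all be tabulated in $N^{o(1)}$ time. An update obtains the new key's rank from the fusion node and then changes the string by one lookup.

The string determines the changes in $o_c$ and $\mu_c$ since the rebuild. Each update changes each $\mu_c$ by at most one. Hence a child whose initial difference is at least $2B+1$ cannot become minimal before the next rebuild, whether we use its true difference or its truncated one. The string therefore determines the set of minimal children, which gives (b).

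The key ranks give (c). Adding the tabulated change to $o_c^0$ gives $o_c$. The node's summary consists of $o_{d+1}$, the value $\mu_c$ at a minimal child, and the smallest key. This gives (d). ∎

Now consider a tree of wide nodes of height $\Delta$ whose leaves partition $[N]$ into intervals. Each node stores its parent and its index among its siblings. The following operations take $O(\Delta)$ amortized time.

**Update at a singleton leaf.** Apply (a) and (d) along the path to the root.

**Smallest key from a given leaf onwards.** Take the leaf's own key, and apply (c) along the path to the root. The resulting key identifies its position through $\beta^{-1}$.

**Last leaf containing a zero of $\eta$, up to a singleton leaf $\{t\}$.** Use the offsets $o_c$ to compute $\eta$ at the first position of every node on the path to $t$. If $\eta(t)=0$, return $\{t\}$.

Otherwise we use $\eta\ge0$. A node $I$ with first position $f$ contains a zero exactly when $\eta(f)+\mathrm{low}(I)=0$. In that case, the children containing zeros are exactly its minimal children. Using (b), find the lowest ancestor that has such a child to the left of the path, and enter the last such child. Then repeatedly descend to the last minimal child.

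*Proof of Theorem C.* Use a balanced tree of degree $B$ with $N$ singleton leaves. It is built in $O(N)$ time and has height $O(\log N/\log\log N)$. Each iteration of the sweep uses a constant number of the operations above. ∎

### 4.3 Proof of Theorem 7

We run the sweep on a tree of constant height, and pay extra only when a new block is needed.

**Permanent structures.** For each block of positions, keep a tree of wide nodes with singleton leaves. These *block trees* have height $O(1+\log g/\log B)=O(1)$. Also keep a balanced binary tree over the blocks, with a summary at each node. All these structures are built in $O(N)$ time.

**Phases.** A *phase* consists of the iterations whose indices $i$ lie in one block. At the start of a phase, all blocks of positions are inactive. Before step 1 we activate the block containing $t$, and before step 3 we activate the block containing $s$, unless they are already active. At most $2g$ blocks become active in a phase. Over the whole sweep, the number of activations is at most
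$$\operatorname{sq}_g(\alpha)+\operatorname{sq}_g(\beta^{-1}\gamma).\tag{4}$$

The binary tree is not updated during a phase. Its summaries remain correct for intervals consisting of inactive blocks.

**Gaps.** A *gap* $G$ is a maximal interval consisting of inactive blocks. Let $z_G$ be the last position at which $\eta$ attains its minimum on $G$. Updates outside $G$ shift all heights in $G$ equally, so they do not change $z_G$. Cut $G$ immediately before $z_G$, obtaining at most two nonempty *pieces*.

We can compute $z_G$ and the summaries of both pieces in $O(\log N)$ time. Indeed, every subinterval of $G$ is a disjoint union of $O(\log N)$ binary-tree nodes and $O(B)$ block-tree nodes, all with correct summaries. Scanning them gives the summary of the subinterval. To find $z_G$, descend from the last node in the decomposition of $G$ that attains the minimum.

**The working tree.** List the gap pieces and the roots of the active block trees in left-to-right order. Store them as the leaves of a $(B,2B)$-tree of wide nodes, each of which also records its interval. There are $O(g)$ such leaves. Together with the active block trees, this forms a working tree of constant height.

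To activate a block, locate its gap. Replace the pieces of that gap by the block and the pieces of the at most two new gaps. This takes $O(1)$ leaf insertions and deletions. Since the height is constant, only $O(1)$ wide nodes are affected. Rebuild them bottom-up, including their children's parent pointers and indices, in $O(B)$ time each. An activation thus costs $O(\log N)$.

**One iteration.** The position $t$ is a singleton leaf of the working tree. Find the last leaf up to $t$ that contains a zero of $\eta$. We claim that $z$ is the first position of this leaf.

This is clear for a singleton. Otherwise the leaf belongs to a gap $G$ that lies entirely before $t$ and contains a zero. Since $\eta\ge0$, the last zero in $G$ is $z_G$. The leaf found is therefore the piece starting at $z_G$, and $z=z_G$.

Thus $[z,N]$ is a union of leaves, and step 2 is one smallest-key query. Step 3 updates singleton leaves. Apart from activations, an iteration takes constant amortized time.

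**Ending a phase.** Recompute the binary-tree ancestors of each active block, mark these blocks inactive, and reset the working tree to a single gap. This costs $O(\log N)$ per active block.

The total time is $O(N)$ plus $O(\log N)$ per activation. With (4), this proves Theorem 7. ∎

## 5. Permutations in O(n log n) time

**Theorem 10.** If $M\subseteq[n]\times[n]$ has exactly one match in every row and column, then $\pi_M$ can be computed in $O(n\log n)$ time.

*Proof.* Instances of constant size are evaluated directly. Otherwise, split $M$ into its upper $n_1=\lfloor n/2\rfloor$ rows and its lower $n_2=\lceil n/2\rceil$ rows. Call the resulting match sets $M_1$ and $M_2$. Recursively compute the seaweed permutations of $M_1^*$ and $M_2^*$, which are permutation instances of sizes $n_1$ and $n_2$. Lemma 3 then gives $\pi_{M_1}$ and $\pi_{M_2}$ in $O(n)$ time.

The network of $M$ has $N=2n$ wires. Its upper part has a permutation $\alpha$ that fixes the first $n_2$ wires and acts as $\pi_{M_1}$ on the others. Its lower part has a permutation $\beta$ that acts as $\pi_{M_2}$ on the first $n+n_2$ wires and fixes the others. By Lemma 2, $\gamma=\pi_M=\alpha*\beta$.

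Let $L$ be the least power of two with $L\ge\log N$, and set
$$k=L^3,\qquad g=L^{12}.$$
We may assume $g\le n$, since this fails only for bounded $n$. We show that Theorem 7 computes $\gamma$ in $O(N)$ time.

Theorem 6 applies to all three of $M_1$, $M_2$ and $M$. The added fixed points meet $O(N/g)$ squares, and translation costs a constant factor. Hence each of $\alpha,\beta,\gamma$ has the following property: after deleting $O(N/L)$ points, it meets
$$O(kNL^2/g)=O(N/L^7)$$
squares. In particular, $\operatorname{sq}_g(\alpha)=O(N/L)$. The deletions are used only in the analysis.

It remains to bound $\operatorname{sq}_g(\beta^{-1}\gamma)$. Call $i$ *exceptional* if $(i,\gamma(i))$ was deleted from $\gamma$, or if $(\beta^{-1}\gamma(i),\gamma(i))$ was deleted from $\beta$. There are $O(N/L)$ exceptional indices.

For a block $K$ of outputs, let $a_K$ be the number of squares with second factor $K$ that meet the retained points of $\gamma$. Define $b_K$ in the same way for $\beta$. Then $\sum_K(a_K+b_K)=O(N/L^7)$.

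Consider the nonexceptional $i$ with $\gamma(i)\in K$. There are at most $g$ of them. They lie in at most $a_K$ blocks, and their images under $\beta^{-1}\gamma$ lie in at most $b_K$ blocks. So the points $(i,\beta^{-1}\gamma(i))$ meet at most
$$\min(g,a_Kb_K)\le\sqrt{g\,a_Kb_K}\le\tfrac12L^6(a_K+b_K)$$
squares. Summing over $K$ and adding the exceptional indices gives $\operatorname{sq}_g(\beta^{-1}\gamma)=O(N/L)$.

The multiplication therefore takes $O(N+(N/L)\log N)=O(N)$ time. The recursion has $O(\log n)$ levels, each of total cost $O(n)$. ∎

Combining Theorem 10 with Lemma 3 gives the following.

**Corollary 11.** The seaweed permutation of any match set can be computed in $O(N+r\log(r+2))$ time.

## 6. Proof of Theorem A

Sort the matches by row and then by column in $O(N+r)$ time. We show how to find the destinations of the left inputs in $O(m+r\log(2+mp/r))$ further time. Applying this also to $M^T$, and using (P2), proves the theorem.

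The label entering a row from the left is smaller than every label entering that row from above. In a row without matches, it passes straight through and changes nothing else. We remove such rows, and so may assume $m\le r$.

By (P1), we may replace all top labels by $\infty$. After any number of rows, let $F$ be the list of columns that carry finite labels downwards, sorted by column and stored with their labels. Its length equals the number of top labels that have left through the right side. Apply Lemma 1, with $i=0$ and $j=n$, to the rows processed so far. It gives
$$|F|\le p.\tag{5}$$

**Bands.** Fix an integer $w\ge2$. Process the rows in bands of $w$ rows, the last band possibly being shorter. Consider a band with $h\le w$ rows and $r_b$ matches. A column is *relevant* if it belongs to $F$ at the top of the band or has a match in the band.

Any other column carries $\infty$ straight down and leaves all horizontal values unchanged. It can therefore be omitted. There are $c\le|F|+r_b$ relevant columns. We list them in order by merging $F$ with the $h$ row lists, in $O((|F|+r_b)\log w)$ time.

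**Tiles.** Divide the relevant columns into consecutive groups of $w$, the last possibly smaller. This divides the band into tiles, which we evaluate from left to right.

A tile has $N_\tau\le2w$ wires and $r_\tau\le w^2$ matches. Compute its seaweed permutation $\beta$ by Corollary 11. Sort its incoming values, breaking ties arbitrarily, and let $\alpha(i)$ be the input carrying the value of rank $i$.

Since $\alpha$ is the permutation of some transposition network, Lemma 2 shows that rank $i$ leaves the tile at output $(\alpha*\beta)(i)$. By (P1), replacing ranks by their values gives the correct outputs. Using Theorem C for the product, the tile costs $O((N_\tau+r_\tau)\log w)$ time.

Within a band,
$$\sum_\tau N_\tau\le h\lceil c/w\rceil+c\le2c+h.$$
So the band costs $O((|F|+r_b+h)\log w)$. This includes forming the next list $F$ and recording the finite labels that leave on the right. The final list $F$ gives the labels that leave at the bottom.

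**Choosing $w$.** Abort the computation if $|F|>rw/m$ at the start of any band. The first band has $F=\emptyset$, and there are at most $m/w$ later bands. Hence the sum of $|F|$ over the processed bands is at most $r$. Since $m\le r$, an attempt costs $O(r\log w)$, whether or not it is aborted.

Try $w=2,4,16,256,\dots$, squaring each time. By (5), any attempt with $w\ge mp/r$ succeeds. The last value tried is therefore at most $\max(2,(mp/r)^2)$. The bounds on the attempts form a geometric series, with total
$$O\big(r\log(2+mp/r)\big).$$
This proves Theorem A. ∎

## 7. Proof of Corollary B

**Range LIS.** Given $a_1,\dots,a_n$, let the rows be the positions and the columns be the distinct values in increasing order. Row $u$ has one match, in the column of $a_u$. Thus there are $n$ rows and $n$ matches, and $p=\ell$.

The band algorithm of Section 6 uses column names only in comparisons, when it merges lists. Each row list is a singleton, so no initial sorting is needed. The algorithm therefore runs directly on the elements in $O(n\log(\ell+1))$ time.

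For each row $u$, it finds the row $d(u)$ at whose right end the label of $u$ leaves. Put $d(u)=\infty$ if that label leaves at the bottom. By (P2) and Lemma 1,
$$\operatorname{LIS}(a_{i+1},\dots,a_j)=\#\{u\in(i,j]:d(u)>j\}.\tag{6}$$
In particular, $\ell$ is now known, and for every $j$ at most $\ell$ indices satisfy $u\le j<d(u)$.

Divide the possible right endpoints into groups $(j_0,j_0+\ell]$. An index counted in (6) for such a group either lies in the group or satisfies $u\le j_0<d(u)$. There are at most $2\ell$ such indices. Their lists are built for all groups in $O(n)$ total time, each by filtering and extending the previous list.

For each group, build a range counting structure on its points $(u,d(u))$. This takes $O(n\log(\ell+1))$ time in total, and evaluates (6) in $O(\log(\ell+1))$ time.

**Circle graphs.** Number the chord endpoints $1,\dots,2n$ around the circle. Represent a chord with endpoints $u<v$ by the match $(u,v)$ in a $2n\times2n$ grid. A set of chords is pairwise crossing exactly when it can be ordered so that
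$$u_1<\dots<u_q<v_1<\dots<v_q.$$
Equivalently, for some $c$ it is a chain in the rows at most $c$ and the columns greater than $c$. The clique number is therefore $\max_{1\le c<2n}H(c,4n-c)$.

Compute the seaweed permutation by Theorem A, and evaluate these scores by Lemma 1 and range counting. One ordinary LIS computation for the best $c$ then returns a maximum clique. The total time is $O(n\log n)$. ∎

## References

- **[C88]** B. Chazelle. A functional approach to data structures and its use in multidimensional searching. *SIAM J. Comput.* 17 (1988).
- **[D89]** P. F. Dietz. Optimal algorithms for list indexing and subset rank. WADS 1989.
- **[DIL07]** E. D. Demaine, J. Iacono, S. Langerman. Retroactive data structures. *ACM Trans. Algorithms* 3 (2007).
- **[F75]** M. L. Fredman. On computing the length of longest increasing subsequences. *Discrete Math.* 11 (1975).
- **[GGK25]** P. Gawrychowski, E. Gorbachev, T. Kociumaka. Core-sparse Monge matrix multiplication: improved algorithm and applications. ESA 2025; arXiv:2408.04613.
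- **[K26]** K. Korogi. Near-linear preprocessing for range weighted longest increasing subsequence queries. arXiv:2610.20983, 2026.
- **[KT09]** P. Krusche, A. Tiskin. String comparison by transposition networks. arXiv:0903.3579, 2009.
- **[NS14]** G. Navarro, K. Sadakane. Fully functional static and dynamic succinct trees. *ACM Trans. Algorithms* 10 (2014).
- **[PT14]** M. Pătraşcu, M. Thorup. Dynamic integer sets with optimal rank, select, and predecessor search. FOCS 2014; arXiv:1408.3045.
- **[S98]** J. P. Schmidt. All highest scoring paths in weighted grid graphs and their application to finding all approximate repeats in strings. *SIAM J. Comput.* 27 (1998).
- **[T15]** A. Tiskin. Fast distance multiplication of unit-Monge matrices. *Algorithmica* 71 (2015); preliminary version in SODA 2010.
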